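# Minimal Lagrangians beyond small deformations: global persistence and existence in dimension two, and an obstruction in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lotay and Pacini proved that minimal Lagrangian and $J$-minimal submanifolds persist under small deformations of a Kähler structure with negative Ricci curvature. In complex dimension two we remove the smallness assumption: as cycles, $J$-minimal surfaces persist between any two such structures whose Ricci forms are symplectomorphic. We also remove the need for an initial minimal surface: every closed oriented embedded monotone Lagrangian surface is homologous to a sum of branched $J$-minimal surfaces. In every dimension $n\ge2$ we show that persistence as an embedded submanifold fails for large Kähler–Einstein deformations.

## 1. Introduction

Throughout, $(M,J,g)$ is a compact connected Kähler manifold of complex dimension $n\ge2$ with $\mathrm{Ric}<0$, and $\sigma$ is minus its Ricci form. The words "Lagrangian" and "Hamiltonian" refer to $\sigma$. Kähler–Einstein (KE) metrics are normalised by $\mathrm{Ric}=-g$, so that $\sigma$ is the Kähler form. The $J$-minimal submanifolds are the critical points of the $J$-volume. They are Lagrangian, and in the KE case they are exactly the minimal Lagrangians [LP, Theorem 2.4].

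### Previous results

* Lotay and Pacini [LP, Theorems 5.2, 5.5, 5.6] proved that a compact minimal Lagrangian persists, locally uniquely, under small KE deformations. They proved the same for $J$-minimal submanifolds under small deformations that fix $J$ and the Kähler class.
* The best global result I know is due to Y.-I. Lee [Lee, Theorem 4]. If $n=2$ and a homology class is represented by a finite union of branched minimal Lagrangian surfaces for one negative KE metric, then it is so represented throughout that connected component of the moduli space of KE metrics.
* Known examples come from special situations, such as real loci, products and degenerations [BR, Ru]. Schoen and Wolfson [SW] minimise area among Lagrangian surfaces, but their minimisers may have conical singularities and need not be minimal. Joyce [Jo, §4.2] proposed an analogue of the Thomas–Yau programme for KE manifolds. Mean curvature flow is known to converge from $C^1$-small Hamiltonian perturbations of a minimal Lagrangian [LT].
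* Imagi [Im] proved uniqueness theorems for minimal and $J$-minimal Lagrangians under hypotheses formulated in the Fukaya category.

### New results

Let $n=2$. A *branched $J$-minimal surface* is a smooth map $f:\Sigma\to M$ from a closed connected Riemann surface which, outside a finite set, is a $J$-minimal immersion conformal for the metric $-\mathrm{Ric}$. In the KE case this is a branched minimal Lagrangian immersion in the usual sense. A *$J$-minimal cycle* is a **nonempty** finite sum $C=\sum m_if_i$ of such maps with positive integer coefficients. Its genus $g(C)$ is the sum of the genera of the domains.

**Theorem A (global persistence).** *Let $(M,J,g)$ and $(M',J',g')$ be compact Kähler surfaces with negative Ricci curvature, and let $\phi:(M,\sigma)\to(M',\sigma')$ be any symplectomorphism. For every $J$-minimal cycle $C$ in $M$ there is a $J'$-minimal cycle $C'$ in $M'$ with $[C']=\phi_*[C]$ and $g(C')\le g(C)$.*

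By Moser's theorem this covers every deformation of $(J,g)$ through Kähler structures with $\mathrm{Ric}<0$, however large. It therefore contains Lee's theorem, which we do not use, and removes its Einstein hypothesis. It also needs no deformation joining the two structures. This matters because symplectomorphic surfaces of general type need not be deformation equivalent [Ca].

Call a Lagrangian $L$ *monotone* if $\sigma=-\pi\mu$ on $H_2(M,L;\mathbb Z)$, where $\mu$ is the Maslov class. By (2.1) below, this holds if $b_1(L)=0$, and it is necessary for $L$ to be Hamiltonian isotopic to a $J$-minimal submanifold.

**Theorem B (existence).** *Let $n=2$ and let $L\subset M$ be a closed, connected, oriented, embedded, monotone Lagrangian surface. Then there is a $J$-minimal cycle $C$ with $[C]=[L]$ and $g(C)\le g(L)$. In particular, every Lagrangian sphere in a negative KE surface is homologous to a sum of branched minimal Lagrangian spheres.*

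*If moreover $g(L)\ge1$, $\pi_2(M)=0$ and $\pi_1(L)\to\pi_1(M)$ is injective, then the inclusion of $L$ is homotopic to a single branched $J$-minimal surface.*

Monotonicity cannot be dropped. A ball quotient contains small Lagrangian tori, but by Gauss–Bonnet it contains no branched minimal spheres or tori.

The next theorem shows that the cycle in Theorems A and B cannot in general be replaced by an embedded surface in the expected Hamiltonian isotopy class. It also shows that, for embedded submanifolds, the smallness assumption of [LP] is necessary in every dimension $n\ge2$.

**Theorem C (failure of embedded persistence).** *Let $n\ge2$, let $d\ge2n+2$ be even, and let $M\subset\mathbb{CP}^{n+1}$ be the Fermat hypersurface of degree $d$ with its KE metric. There are a minimal Lagrangian sphere $S'\subset M$ and a loop $(M_t)_{t\in[0,1]}$ of smooth hypersurfaces based at $M$ whose symplectic monodromy takes $S'$ to a sphere that is not Hamiltonian isotopic to any minimal Lagrangian.*

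*In particular, $S'$ does not extend to a smooth family of embedded minimal Lagrangians in the KE manifolds $M_t$.*

The proof also gives a uniqueness statement with a universal constant and no unobstructedness hypothesis.

**Theorem D.** *Two distinct closed connected embedded $J$-minimal submanifolds that are Hamiltonian isotopic have Hofer distance at least $\pi$.*

I do not prove analogues of Theorems A and B for $n\ge3$.

### Method

Theorems A and B are proved by a continuity method for a Monge–Ampère equation on a contact 5-manifold. Treating solutions of such equations as holomorphic curves goes back to Gromov [Gr] and Labourie [Lab]. Avoiding non-immersed curves along a generic path is familiar from the symplectic isotopy problem (Shevchishin, Sikorav). Negative curvature gives a maximum principle, which yields both openness and an area bound.

Theorems C and D combine the index argument of Thomas and Yau [TY] with holomorphic strips through a prescribed point, as in Barraud and Cornea [BC]. The example is suggested by the angle condition for Lawlor necks, which underlies the wall-crossing picture of Joyce and Thomas.

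## 2. Preliminaries

### The Maslov form

An oriented Lagrangian plane with positive basis $v_1,\dots,v_n$ determines a unit vector
$$s=\frac{v_1\wedge\dots\wedge v_n}{|v_1\wedge\dots\wedge v_n|}\in K_M^{-1}.$$
Define a 1-form $\Xi$ on the Lagrangian Grassmannian bundle of $M$ by $\nabla s=i\,\Xi\otimes s$. It does not depend on the orientation. Since $K_M^{-1}$ has curvature $i\sigma$, the form $d\Xi$ is the pull-back of $\sigma$. On each fibre, $\Xi$ is the differential of the Lagrangian angle.

For a Lagrangian $L$, let $\xi_L$ be the pull-back of $\Xi$ by the Gauss map. This closed form is minus the Maslov form of [LP]. By [LP, Theorem 2.4], $L$ is $J$-minimal if and only if $\xi_L=0$.

Let $u$ map a compact oriented surface with boundary to $M$, and suppose its boundary is lifted to the Grassmannian with Maslov index $\mu$. Trivialising $u^*K_M^{-1}$ and applying Stokes' theorem gives
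$$\int_{\partial}\Xi=\int u^*\sigma+\pi\mu.\tag{2.1}$$

### A consequence of unique continuation

**Lemma 2.1.** *Let $\mathcal D$ be an invertible scalar elliptic operator of order two, with smooth real coefficients, on a closed connected manifold $N$ of dimension at least two. Let $B\subset N$ be open and nonempty. Let $\delta$ be a distribution with finite support $F$ such that $\delta(\mathcal D^{-1}v)=0$ for all $v\in C_c^\infty(B)$. Then, at each point of $F$, the top-order symbol of $\delta$ is divisible by the principal symbol of $\mathcal D$.*

*Proof.* The distribution $w=\delta\circ\mathcal D^{-1}$ satisfies $\mathcal D^tw=\delta$ and vanishes on $B$. It is smooth on the connected set $N\setminus F$, so it vanishes there by Aronszajn's unique continuation theorem. Thus $w$ is a finite sum of derivatives of Dirac masses. Compare top-order terms in $\mathcal D^tw=\delta$. ∎

## 3. Global continuation in dimension two

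### 3.1 The setting

Let $P\to M$ be a principal circle bundle over a closed 4-manifold, with generating vector field $R$. Let $\alpha$ be a connection form, with $\alpha(R)=1$, whose curvature $d\alpha=\sigma$ is symplectic on $M$. Put $\mathcal H=\ker\alpha$.

Call a complex 2-form $\Psi=\gamma+i\beta$ on $P$ *admissible* if it satisfies the following conditions.

1. $\iota_R\Psi=0$.
2. Each $\mathcal H_p$ has linear coordinates $z_k=x_k+iy_k$ in which $\sigma=\sum dx_k\wedge dy_k$ and $\Psi=dz_1\wedge dz_2$.
3. $\mathcal L_R\Psi=-ic\Psi$ for some function $c>0$.

If $\psi:P\to\mathbb R$ is $C^1$-small, then $e^{-i\psi}\Psi$ is again admissible.

The coordinates in (2) define a metric on $\mathcal H$, and the identity
$$\beta(v,w)=\sigma(v,Iw)\tag{3.1}$$
defines an orthogonal complex structure $I$ on $\mathcal H$. An oriented plane in $\mathcal H$ is an $I$-complex line exactly when $\sigma$ and $\beta$ vanish on it and $\gamma$ is positive on it. In that case $\gamma$ is its area form.

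A *$\Psi$-curve* is a nonconstant smooth map $u:(\Sigma,j)\to P$ from a closed connected Riemann surface such that
$$u^*\alpha=0,\qquad du\circ j=I\circ du .$$
Its area is $\int u^*\gamma$. We define $\Psi$-cycles and their genus as in the introduction, and count their area with multiplicity.

**Theorem 3.1.** *Let $\Psi_t$, $t\in[0,1]$, be a smooth path of admissible forms. For every $\Psi_0$-cycle $C_0$ there is a homologous $\Psi_1$-cycle $C_1$ with $g(C_1)\le g(C_0)$.*

Extend $I$ to an almost complex structure $\hat I$ on $P\times\mathbb R_\tau$ by $\hat I\partial_\tau=R$. Any $\hat I$-holomorphic map $(u,\tau)$, even a locally defined one, satisfies
$$u^*\sigma=0,\qquad u^*\beta=0,\qquad u^*\alpha=*d\tau .\tag{3.2}$$
Hence $\tau$ is harmonic. The $\Psi$-curves are exactly the closed $\hat I$-holomorphic curves in $P\times\{0\}$. We may therefore use the following standard facts.

* **Local structure** [MS, Chapter 2 and Appendix E]. Every curve is a branched cover of a simple curve. A simple curve has only finitely many critical or non-injective points. In a centred chart with $\hat I(0)=i$, a curve has the form $az^m+O(|z|^{m+1})$ with $a\ne0$. Its Taylor polynomial of degree $2m-1$ is holomorphic, because $\bar\partial u=O(|u||du|)$.
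* **Gromov compactness** [Gr, IS]. For a compact family of almost complex structures on a compact manifold, here $P\times S^1$, the areas of nonconstant curves have a positive lower bound. A sequence of curves of bounded area and genus subconverges to a nodal curve. Area and homology class pass to the limit, and the sum of the genera does not increase. Given the area bound, no taming symplectic form is required.

### 3.2 The linearised equation

Since $\mathcal H$ is symplectic of rank four, there are unique 1-forms $\nu,\nu'$ vanishing on $R$ such that $d\beta=\nu\wedge\sigma$ and $d\gamma=\nu'\wedge\sigma$ on $\mathcal H$. For a $\Psi$-curve $u$, define
$$\mathcal Dh=d{*dh}+u^*\nu\wedge dh-(c\circ u)\,h\,u^*\gamma .$$
This operator is elliptic with smooth coefficients on all of $\Sigma$, including the critical points of $u$. It has index zero. Since $u^*\gamma$ is nonnegative and not identically zero, the strong maximum principle shows that $\mathcal D$ is injective. Hence $\mathcal D$ is invertible.

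**Lemma 3.2.** *Let $Z$ be a vector field along a $\Psi$-curve $u$, and put $h=\alpha(Z)$.*

*(a) Suppose that*
$$dh=-\sigma(Z,du).\tag{3.3}$$
*Then the first variations of $u^*\beta$ and of $\int u^*\gamma$ along $Z$ are $\mathcal Dh$ and $\int u^*\nu'\wedge dh$ respectively.*

*(b) Suppose that $Z+b\,\partial_\tau$ solves the linearised Cauchy–Riemann equation, for some variation of $j$ and some variation $\dot\Psi$ through admissible forms. Then $b$ is constant, (3.3) holds, and $\mathcal Dh=-u^*\dot\beta$.*

*Proof.* (a) Write $Z=hR+Y$ with $Y\in\mathcal H$. By Cartan's formula, the variation of $u^*\beta$ is
$$d\big(\beta(Y,du)\big)+h\,u^*(\iota_Rd\beta)+u^*(\iota_Yd\beta).$$
By (3.1) and (3.3), $\beta(Y,du)=-dh\circ j=*dh$. Conditions (1) and (3) give $\iota_Rd\beta=-c\gamma$. Since $u^*\sigma=0$, the last term is $-u^*\nu\wedge\sigma(Y,du)=u^*\nu\wedge dh$. The sum is $\mathcal Dh$.

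The computation for $\gamma$ is the same. The exact term integrates to zero, and $\iota_Rd\gamma=c\beta$ pulls back to zero.

(b) Each equation in (3.2) is a pointwise combination, with smooth coefficients, of the components of the Cauchy–Riemann equation. So the linearisations of (3.2) hold. The first and third read
$$d\big(\sigma(Z,du)\big)=0,\qquad dh+\sigma(Z,du)=*db .$$
Thus $b$ is harmonic, hence constant, and (3.3) follows. By (a), the linearisation of the second equation is $\mathcal Dh+u^*\dot\beta=0$. ∎

Fix a path $\Psi_t$. After reparametrising, we may extend it constantly beyond $[0,1]$. Let $E$ be a separable Banach space included continuously and densely in $C^\infty(P,\mathbb R)$. For $\psi$ in a small open ball $E_0\subset E$ about zero, put
$$\Psi_{t,\psi}=e^{-i\psi}\Psi_t .$$
These forms are admissible, and their functions $c$ have a uniform positive lower bound.

### 3.3 Immersed curves and the area bound

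**Lemma 3.3.** *An immersed $\Psi_{t,\psi}$-curve extends to a smooth family of immersed curves for all nearby parameters. For fixed $\psi$, this family satisfies*
$$\Big|\frac{d}{dt}\mathrm{Area}(u_t)\Big|\le\Lambda\,\mathrm{Area}(u_t),$$
*where $\Lambda$ depends only on the path and on $E_0$.*

*Proof.* By the Legendrian neighbourhood theorem, the Legendrian immersions near $u$ are, up to parametrisation, the 1-jets $j^1h$ of small functions on $\Sigma$. Such an immersion is a curve, for its induced conformal structure, exactly when $(j^1h)^*\beta_{t,\psi}=0$. This is a second-order scalar equation, and its linearisation is $\mathcal D$ by Lemma 3.2(a). The implicit function theorem in $C^{2,1/2}$ and elliptic regularity give the family.

Now put $h=\alpha(\partial_tu_t)$, so that $\mathcal Dh=-u^*\dot\beta$. Use the induced metric on $\Sigma$, whose area form is $dA=u^*\gamma$. The forms $u^*\nu$, $u^*\nu'$, $u^*\dot\beta$ and $u^*\dot\gamma$ are bounded in this metric, independently of the curve. The constants $C$ below are also independent of the curve.

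Evaluating the equation at the extrema of $h$ gives $|h|\le C$. Multiplying it by $h$ and integrating gives
$$\int|dh|^2dA\le C\int|dh|\,dA+C\,\mathrm{Area}(u_t).$$
Hence $\int|dh|^2dA\le C\,\mathrm{Area}(u_t)$. By Lemma 3.2(a),
$$\frac d{dt}\mathrm{Area}(u_t)=\int u^*\nu'\wedge dh+\int u^*\dot\gamma ,$$
and the Cauchy–Schwarz inequality finishes the proof. ∎

### 3.4 Branch points do not occur along a generic path

**Lemma 3.4.** *For $\psi$ in a residual subset of $E_0$ and for every $t\in[0,1]$, every simple $\Psi_{t,\psi}$-curve is immersed.*

*Proof.* Let $u:(\Sigma,j)\to P$ be a simple $\Psi_{t,\psi}$-curve with critical points $z_1,\dots,z_r$, where $r\ge1$, of multiplicities $m_i\ge2$. We show that nearby curves with the same multiplicities occur only for a meagre set of perturbations.

*Step 1: a local system of equations.* Choose two regular points $w_1,w_2$, and local codimension-two submanifolds $N_1,N_2\subset P$ meeting $u$ transversally at these points. The surface marked by the $z_i$ and $w_l$ is stable. Let $\mathcal T$ be a Teichmüller slice through $j$ for this marked surface.

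Take as unknowns a map $(u',\tau):\Sigma\to P\times\mathbb R$ of class $W^{k,2}$, with $k$ large, and $j'\in\mathcal T$. Take $(t',\psi')$ as parameters. Impose the following conditions:

* the Cauchy–Riemann equation holds;
* the derivatives of $u'$ of orders $1,\dots,m_i-1$ vanish at $z_i$;
* $u'(w_l)\in N_l$ for $l=1,2$, and $\tau(z_1)=0$.

Every nearby curve with the same multiplicities at nearby points can be reparametrised to solve this system.

The derivative of the system in the unknowns is Fredholm. Project the system onto the range of its full derivative at our solution. The implicit function theorem then shows that the nearby solutions lie in a separable Banach manifold $\mathcal N$ whose tangent space at our solution is the kernel of the full derivative.

The projection $\mathcal N\to\mathbb R\times E$ is Fredholm of index $\dim\mathcal K-\operatorname{codim}\mathcal R$. Here $\mathcal K$ is the space of linearised solutions with $(\dot t,\dot\psi)=0$, and $\mathcal R$ is the space of $(\dot t,\dot\psi)$ for which the linearised system is solvable. We claim that this index is at most $-2$.

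*Step 2: expansion at a critical point.* Take any solution of the linearised system. It is smooth by elliptic regularity. Its $\tau$-component is zero, by Lemma 3.2(b) and the last constraint. Call its $P$-component $Z$, and put $h=\alpha(Z)$.

Work in centred charts at a critical point of multiplicity $m$. The constraints give $Z=Z(0)+O(|z|^m)$. Also $\sigma_{u(z)}=\sigma_0+O(|z|^m)$. Integrating (3.3) gives
$$h(z)=h(0)-\sigma_0\big(Z(0),u(z)\big)+O(|z|^{2m}).\tag{3.4}$$
We have $u=az^m+O(|z|^{m+1})$. If $m=2$, then more precisely $u=az^2+a'z^3+O(|z|^4)$. The vectors $a,a'$ lie in $(\mathcal H,I)$, because these Taylor polynomials are holomorphic and have no $\tau$-component. We distinguish two types of critical point.

*Type I: $m=2$ and $a'\notin\mathbb Ca$.* By (3.4), $\partial_zh(0)=0$. If $h\equiv0$, then $Z(0)$ lies in $\mathcal H$ and is $\sigma$-orthogonal to $\mathbb Ca+\mathbb Ca'=\mathcal H$. Thus $Z(0)=0$.

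*Type II: all other cases.* If $m\ge3$, then (3.4) gives $\partial_zh(0)=\partial_z^2h(0)=0$. If $m=2$, change the holomorphic coordinate so that $a'=0$. Then (3.4) gives $\partial_zh(0)=\partial_z^3h(0)=0$. In both cases, $h\equiv0$ forces $Z(0)$ to lie in the $\sigma$-orthogonal complement of $\mathbb Ca$ in $\mathcal H$, which is $\mathbb Ca$ itself.

Let $r'$ be the number of critical points of type II.

*Step 3: $\dim\mathcal K\le2r'$.* For an element of $\mathcal K$ we have $\mathcal Dh=0$, so $h=0$. By Step 2, it suffices to show that the element is zero whenever every $Z(z_i)$ is zero.

By (3.3), $Z$ is $\sigma$-orthogonal in $\mathcal H$ to the Lagrangian tangent planes of $u$. So $Z=du(X)$ for a vector field $X$ defined away from the $z_i$. Near $z_i$ we have $Z=O(|z|^{m_i})$, so $X=O(|z|)$. Transversality to $N_l$ gives $X(w_l)=0$.

The pair $(du(X),\mathcal L_Xj)$ solves the linearised Cauchy–Riemann equation. It follows that the variation $\dot j\in T_j\mathcal T$ equals $\mathcal L_Xj$ away from the $z_i$. Thus $X$ is a bounded solution of a $\bar\partial$-equation with smooth right-hand side, so it is smooth on $\Sigma$. It vanishes at all marked points. The slice property gives $\dot j=0$, and stability then gives $X=0$.

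*Step 4: $\operatorname{codim}\mathcal R\ge2(r+r')$.* For $(\dot t,\dot\psi)\in\mathcal R$, the function $h=-\mathcal D^{-1}(u^*\dot\beta)$ satisfies the $r+r'$ complex conditions found in Step 2. We show that the corresponding real conditions are independent, already for $\dot t=0$. In that case $-u^*\dot\beta=(\dot\psi\circ u)\,u^*\gamma$.

Suppose that a nontrivial combination
$$\delta(h)=\sum\operatorname{Re}\big(c_{ik}\,\partial_z^kh(z_i)\big)$$
vanishes for all $\dot\psi\in E$. By density it vanishes for all smooth $\dot\psi$. Since $u$ is simple, the forms $(\dot\psi\circ u)\,u^*\gamma$ include every 2-form supported in some small disc. By Lemma 2.1, the top-order symbol of $\delta$ at a point of its support is divisible by the symbol $|\zeta|^2$ of the Laplacian. But that top-order symbol is a nonzero harmonic polynomial, which is a contradiction.

*Step 5: conclusion.* The index of $\mathcal N\to\mathbb R\times E$ is at most $2r'-2(r+r')\le-2$. So, after shrinking $\mathcal N$, the projection $\mathcal N\to E$ has negative index. Its image is meagre by the Sard–Smale theorem.

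There are countably many choices of genus and multiplicities. For each choice, the space of tuples $(u,j,z_1,\dots,z_r,t,\psi)$ is separable and metrisable, so countably many of the neighbourhoods above cover it. ∎

### 3.5 Removing initial branch points

**Lemma 3.5.** *Let $u$ be a simple $\Psi$-curve. There are arbitrarily $C^\infty$-small functions $\psi$ for which $u$ is homotopic to an immersed $e^{-i\psi}\Psi$-curve.*

*Proof.* We work near one critical point at a time. Choose centred coordinates in $\mathbb C^2\times\mathbb C$ on $P\times\mathbb R$ such that $\hat I(0)=i$ and $\tau$ is the real part of the last coordinate. Dilate the domain by $\epsilon^{-1}$ and the target by $\epsilon^{-m}$. As $\epsilon\to0$, the map $u$ converges smoothly to $(az^m,0)$ on the closed unit disc $D$, and $\hat I$ converges to $i$. On $C^{2,1/2}(D,\mathbb C^3)$ consider
$$F(v)=\big(\partial_xv+\hat I(v)\partial_yv,\ \tau\circ v|_{\partial D}\big).$$

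When $\hat I=i$, this map is linear and has a bounded right inverse, given by the Cauchy and Schwarz integrals. Its kernel contains $(\kappa z,0)$ for every $\kappa\in\mathbb C^2$. Fix $\epsilon$ small. The implicit function theorem gives zeros $v_\kappa$ of $F$ for small $\kappa$, such that $v_0=u$ and the derivative in $\kappa$ is $C^1$-close to $\kappa\mapsto(\kappa z,0)$.

The function $\tau\circ v_\kappa$ is harmonic and vanishes on $\partial D$. So it is zero, and $v_\kappa$ is a local $\Psi$-curve. The $\mathbb C^2$-component of $\partial_xv_\kappa(z)$ is a submersion as a function of $(\kappa,z)$. Its zero set has real dimension two, so $v_\kappa$ is an immersion for almost every small $\kappa\in\mathbb C^2$.

Choose a closed annulus in the interior of $D$ consisting of regular injective points of $u$. In a Legendrian neighbourhood of this annulus, $v_\kappa$ is the 1-jet of a function that tends smoothly to zero with $\kappa$. Cutting off this function joins $v_\kappa$ to $u$. Doing this at each critical point gives a Legendrian immersion $u'$ close to $u$.

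We have $u'^*\Psi=e^{i\vartheta}dA$, where $\vartheta$ is small and supported in the annuli. There $u'$ is embedded and meets no other part of its image, uniformly as $\kappa\to0$. Hence $\vartheta=\psi\circ u'$ for a small smooth function $\psi$ on $P$. With its induced conformal structure, $u'$ is an $e^{-i\psi}\Psi$-curve. ∎

### 3.6 Proof of Theorem 3.1

Replacing a multiple cover by a multiple of the underlying simple curve preserves area and homology class, and does not increase genus. We can also treat the components separately. So assume that $C_0$ is a single simple curve $u$.

By Lemma 3.5, after replacing $\Psi_t$ by $e^{-i(1-t)\psi_0}\Psi_t$ for a small $\psi_0$, we may assume that $u$ is immersed. Put $A_0=\mathrm{Area}(u)+1$.

Fix a small $\psi$ in the residual set of Lemma 3.4. Let $G$ be the set of $t\in[0,1]$ for which there is a $\Psi_{t,\psi}$-cycle homologous to $u$, of genus at most $g(C_0)$ and area at most $A_0e^{\Lambda t}$. By Lemma 3.3, $0\in G$.

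The set $G$ is closed. Indeed, the lower bound on the area of a curve bounds both the number of components and their multiplicities, so Gromov compactness applies to each component. The limit cycle is nonempty because area passes to the limit.

Now let $t\in G$ with $t<1$. Replace the components of the cycle by the underlying simple curves. These are immersed by Lemma 3.4, so Lemma 3.3 gives $[t,t+\epsilon]\subset G$ for some $\epsilon>0$. Therefore $\max G=1$.

Finally, let $\psi\to0$ through the residual set and apply Gromov compactness once more, with the area bound $A_0e^\Lambda$. ∎

### 3.7 Proofs of Theorems A and B

Let $J$ be any $\sigma$-compatible almost complex structure on $M$, and let $P$ be the circle bundle of $K_J^{-1}$. Define the *tautological form* $\Psi$ as follows. At a point $p$ over $x$, it is the pull-back of the $(2,0)$-form at $x$ that is positive on $p$ and normalised as in (2). This form is admissible, with $c=1$, for every connection of curvature $\sigma$.

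Suppose that $(J,g)$ is Kähler with Ricci form $-\sigma$, and that $\alpha$ is the connection induced by $g$. Let $u$ be a $\Psi$-curve and $f$ its projection to $M$. At regular points, $f$ is conformal and Lagrangian, and $u$ is the vector $s$ determined by its tangent plane. Hence $\xi_f=u^*\alpha=0$, and $f$ is a branched $J$-minimal surface.

Conversely, let $f$ be a branched $J$-minimal surface. Then $s$ is a parallel section of the flat bundle $f^*K_M^{-1}$ away from finitely many points. It therefore extends smoothly over these points and defines a $\Psi$-curve.

Theorem 3.1 also applies when the connection moves along a path $\alpha_t$ of fixed curvature $\sigma$. To see this, define an $\alpha_t$-horizontal field $X_t$ by $\iota_{X_t}\sigma=-\dot\alpha_t$. Its flow $\chi_t$ is circle-equivariant and satisfies $\chi_t^*\alpha_t=\alpha_0$. Apply the theorem to $\chi_t^*\Psi_t$.

**Proof of Theorem A.** Identify $M'$ with $M$ using $\phi$. Join $J$ to $J'$ through compatible almost complex structures $J_t$, and identify their circle bundles smoothly. Let $\Psi_t$ be the tautological forms. The connections induced by $g$ and $g'$ both have curvature $\sigma$, so we may take $\alpha_t$ to be their linear interpolation. Lift $C$, apply Theorem 3.1, and project. ∎

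**Proof of Theorem B.** By (2.1) and monotonicity, $[\xi_L]$ vanishes on the kernel of $H_1(L)\to H_1(M)$. So it is the restriction of a class in $H^1(M;\mathbb R)$. Since $L$ is embedded, functions on $L$ extend to $M$. Hence $\xi_L=\eta|_L$ for a closed 1-form $\eta$ on $M$.

Keep the tautological form $\Psi$ fixed and put $\alpha_t=\alpha-(1-t)\eta$. The lift $s:L\to P$ satisfies $s^*\alpha_0=\xi_L-\eta|_L=0$ and $s^*\Psi>0$. It is therefore a curve for $(\alpha_0,\Psi)$. Theorem 3.1 gives the required cycle.

For the last assertion, repeat §3.6 with $G$ defined by the existence of a single curve on $L$ that satisfies the area bound and whose projection is homotopic to the inclusion. In the openness step, continue the underlying simple curve and compose with the covering map.

In the compactness steps, every pinched loop is null-homotopic in $M$, hence contractible in $L$. The limit thus consists of one component of genus $g(L)$ together with spheres. Since $\pi_2(M)=0$, discarding the spheres does not change the homotopy class of the projection. The remaining component is nonconstant because it is injective on $\pi_1(L)\neq1$. ∎

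## 4. The obstruction to embedded persistence

From now on $n\ge2$ is arbitrary, and all Lagrangians are closed, connected and embedded.

### 4.1 An angle inequality

Given transverse Lagrangian planes $\Pi_0,\Pi_1$, there is a unitary frame in which $\Pi_0=\mathbb R^n$ and $\Pi_1=\bigoplus e^{i\theta_k}\mathbb R$ with $0<\theta_k<\pi$. Put
$$\angle(\Pi_0,\Pi_1)=\sum\theta_k\in(0,n\pi).$$
This is the integral of $\Xi$ along the *short path* $\bigoplus e^{it\theta_k}\mathbb R$, $t\in[0,1]$. The short path depends continuously on the compatible complex structure, so its homotopy class does not depend on that structure.

The Hofer distance between two Lagrangians is the infimum of $\|H\|=\int_0^1(\max H_t-\min H_t)\,dt$ over Hamiltonians $H$ taking one to the other. Let $\hbar(L)\in(0,\infty]$ be the supremum, over compatible almost complex structures, of the least area of a nonconstant holomorphic sphere or disc with boundary on $L$. If $\xi_L$ is exact, then $\hbar(L)\ge\pi$ by (2.1).

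**Proposition 4.1.** *Let $L_0,L_1$ be transverse Lagrangians with $\xi_{L_i}=d\vartheta_i$. Suppose they are Hamiltonian isotopic, at Hofer distance less than $\hbar(L_0)$. For $x\in L_0\cap L_1$ put*
$$a(x)=\angle(T_xL_0,T_xL_1)+\vartheta_0(x)-\vartheta_1(x).$$
*Then there are $x,y\in L_0\cap L_1$ with $a(y)-a(x)>n\pi$.*

*Proof.* Choose $H$, with flow $\varphi_t$, such that $\varphi_1(L_1)=L_0$ and $\|H\|<\hbar(L_0)$. Choose a compatible $I$ with no nonconstant spheres, or discs on $L_0$, of area at most $\|H\|$. By Gromov compactness the same holds throughout a neighbourhood $\mathcal U$ of $I$.

Choose a path $I_t$ close to $I$ such that all finite-energy strips for $(L_0,L_1)$ and $\varphi_t^*I_t$ are regular [FHS]. Let $I_{\kappa,t}$, $\kappa\in[0,1]$, be a homotopy in $\mathcal U$ from $I$ to $I_t$.

We first find a strip through any given $p\in L_0\setminus L_1$, by the standard argument of [Gr, BC]. Take a smooth family of compactly supported functions $\chi_b:\mathbb R\to[0,1]$, $b\ge0$, each nondecreasing for $s\le0$ and nonincreasing for $s\ge0$. Require that their derivatives are bounded uniformly in $b$, that $\chi_0=0$, and that $\chi_b=1$ on $[-b,b]$ for $b\ge1$. Consider finite-energy maps $u:\mathbb R\times[0,1]\to M$ with boundary on $L_0$ such that
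$$\partial_su+I_{\chi_b(s),t}\big(\partial_tu-\chi_b(s)X_{H_t}\big)=0,\qquad u(0,0)=p .$$
These extend to discs, and we restrict to the trivial class in $\pi_2(M,L_0)$. For fixed $b$ this problem has index zero.

The energy identity bounds the energy by $\|H\|$. So no bubbling occurs, and the solution set is compact over bounded intervals of $b$. For $b=0$ the only solution is the constant one, and it is regular. By invariance of the mod 2 degree, a solution exists for every $b$.

Let $b\to\infty$, pass to a limit $u$ on compact sets, and put $v(s,t)=\varphi_t^{-1}(u(s,t))$. This is a finite-energy $\varphi_t^*I_t$-holomorphic strip with $v(s,i)\in L_i$ and $v(0,0)=p$. It is nonconstant because $p\notin L_1$.

Thus evaluation at $(0,0)$ maps the manifold of nonconstant strips onto a set containing $L_0\setminus L_1$. By Sard's theorem, some nonconstant strip $v$ has index $\mu\ge n$. Let $x,y$ be its limits as $s\to-\infty,+\infty$. Its index is the Maslov index of the boundary loop closed up by the short path at $y$ and the reversed short path at $x$ [Fl]. By (2.1),
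$$a(y)-a(x)=\int v^*\sigma+\pi\mu>n\pi .\qquad∎$$

### 4.2 Achieving transversality

**Lemma 4.2.** *Let $N$ be $J$-minimal, and let $Y$ be a finite union of closed submanifolds with $N\not\subset Y$. There are arbitrarily small Hamiltonian deformations $N'$ of $N$, transverse to each of these submanifolds, such that $\xi_{N'}=d\vartheta$ with $\vartheta=0$ near $N'\cap Y$.*

*Proof.* Work in a Weinstein neighbourhood of $N$ with $\sigma=\sum dx_k\wedge dy_k$, and let $N_f$ be the graph of $df$. Let $\Theta(f)(x)$ be the integral of $\Xi$ along the path of tangent planes to $N_{tf}$ over $x$, for $t\in[0,1]$. Since $d\Xi$ is the pull-back of $\sigma$, Cartan's formula gives
$$\xi_{N_f}=d\big(\Theta(f)-f\big).$$

Along a variation $Z$ of $N$, the value of $\Xi$ is $\operatorname{Im}\operatorname{tr}_{\mathbb C}(v\mapsto\nabla_vZ)$. For the variation induced by a function $h$, the field $Z$ is $J\operatorname{grad}h$ plus a tangent field, where the gradient is taken on $N$ with respect to $-\mathrm{Ric}$. The tangent field contributes nothing because $\xi_N=0$. The linearisation of $f\mapsto\Theta(f)-f$ is therefore
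$$\mathcal Dh=\operatorname{div}\operatorname{grad}h+Vh-h$$
for some vector field $V$ (compare [LP, §4]). It is invertible by the maximum principle. So each small smooth $\vartheta$ equals $\Theta(f_\vartheta)-f_\vartheta$ for a small smooth $f_\vartheta$ depending smoothly on $\vartheta$.

Choose a nonempty open set $B\subset N$ whose closure misses $Y$. For $x\in N\cap Y$, the map
$$C_c^\infty(B)\to T_x^*N,\qquad\vartheta\mapsto d(\mathcal D^{-1}\vartheta)(x)$$
is onto. Otherwise a nonzero distribution of order one supported at $x$ would contradict Lemma 2.1. By compactness, a single finite-dimensional subspace $E'\subset C_c^\infty(B)$ gives surjectivity for all $x\in N\cap Y$.

Hence $(\vartheta,x)\mapsto df_\vartheta(x)\in M$ is a submersion along the preimage of $Y$, for $\vartheta\in E'$ small. By parametric transversality, $N'=N_{f_\vartheta}$ has the required properties for almost every small $\vartheta\in E'$. ∎

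**Proof of Theorem D.** Suppose that $L_0\ne L_1$ are $J$-minimal, at Hofer distance less than $\hbar(L_0)$. Apply Lemma 4.2 with $N=L_1$ and $Y=L_0$, and take $\vartheta_0=0$. At every point of $L_0\cap N'$ we then have $a=\angle\in(0,n\pi)$. This contradicts Proposition 4.1. So the distance is at least $\hbar(L_0)\ge\pi$. ∎

### 4.3 Proof of Theorem C

Write $M$ as the projective closure of $\{x_0^d+\dots+x_n^d=1\}\subset\mathbb C^{n+1}$.

*Step 1: two minimal spheres.* The real locus $S$ is a sphere. Choose positive $\theta_1,\dots,\theta_n\in\frac{2\pi}d\mathbb Z$ with $\sum\theta_k=\pi$. Put
$$U=\operatorname{diag}(1,e^{i\theta_1},\dots,e^{i\theta_n}),\qquad S'=U(S).$$
By uniqueness of the KE metric, complex conjugation and the diagonal symmetries of $M$ are isometries. So $S$ and $S'$ are totally geodesic Lagrangians.

They meet transversally, exactly at $p_\pm=(\pm1,0,\dots,0)$. The diagonal symmetries fixing $p_\pm$ force the coordinate axes of $T_{p_\pm}M$ to be orthogonal. Therefore
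$$\angle(T_{p_\pm}S,T_{p_\pm}S')=\pi.\tag{4.1}$$

The map $x_0\mapsto-x_0$ exchanges $p_\pm$ and reverses the orientations of both spheres, so $S\cdot S'=\pm2$. Let $\Omega$ be the residue of $dx_0\wedge\dots\wedge dx_n/(\sum x_k^d-1)$. Since $d-n-2\ge2$, both $\Omega$ and $x_1^2\Omega$ are holomorphic on $M$. Both have nonzero integral over $S$, and $U^*$ multiplies them by the distinct numbers $-1$ and $-e^{2i\theta_1}$. Hence $[S]$ and $[S']$ are linearly independent.

*Step 2: the Dehn twist in $S$ is a monodromy.* Let $F=\sum(x_k^d+c_kx_k^2)$ with $c_k>0$. The nonzero critical values of the $k$-th summand are $r_kw$, where $w^{(d-2)/2}=-1$ and $r_k>0$ can be prescribed by choosing $c_k$. Choose the $r_k$ linearly independent over the real algebraic numbers.

A critical value of $F$ can then be real only if each $w$ occurring in it is real, hence equal to $-1$. So the projective closure $X_r$ of $\{F=r\}$ is smooth for $r>0$, and $X_0$ has a single node, at the origin. After rescaling coordinates, $X_r$ tends to $M$ as $r\to\infty$. We obtain a path of real hypersurfaces from $M$ to $X_0$, smooth except at $X_0$.

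Equip these hypersurfaces with the multiple of the Fubini–Study form that is cohomologous to the KE form. Symplectic parallel transport along the path commutes with conjugation. It therefore carries $S$ to the real loci, which shrink to the node. So $S$ is the vanishing sphere. By the symplectic Picard–Lefschetz theorem [Se, §1], the monodromy around $X_0$ is symplectically isotopic to a Dehn twist in $S$.

The Moser isotopy along the segment from the Fubini–Study form to the KE form depends smoothly on the hypersurface and commutes with conjugation. So the same conclusion holds for the KE forms. Since $b_1(M)=0$, symplectic isotopies are Hamiltonian. Reversing the loop gives the inverse twist, so the sign convention for twists does not matter.

*Step 3: a model for the twisted sphere.* Identify a neighbourhood of $S$ with a neighbourhood of the zero section in $T^*S^n$, so that $\sigma=\sum dx_k\wedge dy_k$ and $S'$ consists of the fibres over $p_\pm$. Identify vectors and covectors using the round metric.

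Choose a smooth function $\lambda:[0,\infty)\to[0,\pi]$ with $\lambda(r)=\pi-r$ near $0$, with $\lambda'<0$ on $[0,1)$, and with $\lambda=0$ on $[1,\infty)$. The twist $T_\epsilon$ moves a covector of length $r$ along the unit-speed geodesic flow for time $\lambda(r/\epsilon)$. For small $\epsilon$, the spheres $L_\epsilon=T_\epsilon(S')$ are all Hamiltonian isotopic, and $[L_\epsilon]=[S']\pm2[S]$.

The twisted part of the fibre over $p\in\{p_+,p_-\}$ is the graph, over $S\setminus\{p\}$, of $\epsilon$ times a fixed smooth 1-form. Thus, away from $p_\pm$, the sphere $L_\epsilon$ consists of $S'$ and two sheets converging smoothly to $S$.

Write $\xi_{L_\epsilon}=d\vartheta_\epsilon$, with $\vartheta_\epsilon=0$ on the untwisted part of $S'$. This is possible because $n\ge2$: the sphere is simply connected and its untwisted part is connected.

**Claim.** *On both sheets, $\vartheta_\epsilon\to0$ locally uniformly as $\epsilon\to0$.*

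On the sheets, $d\vartheta_\epsilon\to\xi_S=0$ locally uniformly. So it suffices to evaluate $\vartheta_\epsilon$ at the point $T_\epsilon(p)$, which is the antipode of $p$.

Let $\ell$ be a unit-speed geodesic starting at $p$, and abbreviate $\lambda=\lambda(r/\epsilon)$. Follow the path $(\ell(\lambda),r\dot\ell(\lambda))$ in $L_\epsilon$ as $r$ decreases from $\epsilon$ to $0$. Take a parallel orthonormal frame $e_1=\dot\ell,e_2,\dots,e_n$. It identifies the tangent spaces of $T^*S^n$ over $\ell$ symplectically with $\mathbb C^n$, with horizontal vectors real and vertical vectors imaginary. By the formula for Jacobi fields on the sphere, $TL_\epsilon$ is spanned by
$$\big(\epsilon^{-1}\lambda'+i\big)e_1,\qquad(\sin\lambda+ir\cos\lambda)\,e_k\quad(k\ge2).$$
The argument of the first vector goes from $\pi/2$ to $\pi-\arctan\epsilon$. The arguments of the others go from $\pi/2$ to $-\arctan\epsilon$.

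Push this path of planes down to the zero section, which sweeps out area $O(\epsilon)$. The form $\Xi$ vanishes along the Gauss lifts of $S'$ and $S$. By Stokes' theorem, $\vartheta_\epsilon(T_\epsilon p)$ therefore equals, up to $O(\epsilon)$, the integral of $\Xi$ along the path at $p$ from $T_pS'$ to $T_pS$ that rotates the first factor by $+\pi/2$ and the others by $-\pi/2$.

That path differs by a loop of Maslov index one from the path rotating every factor by $-\pi/2$. The latter is homotopic to the reverse of the short path from $T_pS$ to $T_pS'$. By (4.1),
$$\vartheta_\epsilon(T_\epsilon p)=\pi-\angle(T_pS,T_pS')+O(\epsilon)=O(\epsilon).$$
This proves the claim.

*Step 4: $\hbar(L_\epsilon)=\infty$.* Since $K_M=\mathcal O(d-n-2)$, a sphere of positive area has $c_1\le-n$. Since $L_\epsilon$ is simply connected, a disc of positive area on it has $\mu\le-2n$. The expected dimensions $2(n-3+c_1)$ and $n-3+\mu$ of the spaces of unparametrised spheres and discs are therefore negative. For a generic almost complex structure there are consequently no somewhere injective spheres or discs.

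Every nonconstant sphere covers a somewhere injective one. By Lazzarini's theorem [Laz], the existence of a nonconstant disc implies the existence of a somewhere injective disc. So there are no nonconstant spheres or discs at all.

*Step 5: the contradiction.* Suppose that a minimal Lagrangian $N$ is Hamiltonian isotopic to the spheres $L_\epsilon$. Its homology class shows that $N\ne S$ and $N\ne S'$. Since $N\setminus\{p_\pm\}$ is connected, it follows that $N\not\subset S\cup S'$.

Lemma 4.2 gives a Hamiltonian deformation $N'$ that is transverse to $S$ and $S'$, misses $p_\pm$, and has $\vartheta=0$ near $N'\cap(S\cup S')$. For small $\epsilon$, the sphere $L_\epsilon$ is transverse to $N'$. The points of $L_\epsilon\cap N'$ converge to points of the finite set $N'\cap(S\cup S')$.

By the claim, the values of $a$ at these points converge to the corresponding angle sums, which lie in $(0,n\pi)$. So, for small $\epsilon$, all values of $a$ lie in $(0,n\pi)$. By Step 4 this contradicts Proposition 4.1.

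Finally, suppose that $S'$ extended to a smooth family of embedded minimal Lagrangians along the loop. A symplectic trivialisation over $[0,1]$ would turn this family into a Lagrangian isotopy from the monodromy image of $S'$ to a minimal Lagrangian. Since $H^1(S^n;\mathbb R)=0$, that isotopy would be Hamiltonian, which we have just excluded. ∎
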